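\documentclass[12pt]{amsart}

\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\ensuremath{\mathbb{C}}}
\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\g}[1]{\ensuremath{\mathfrak{#1}}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title[Hypersurfaces of large constant mean curvature]{Embedded hypersurfaces of
large constant mean curvature\\ in solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed embedded hypersurface of large constant mean
curvature is a sphere, unique up to congruence, in every homogeneous
manifold of negative curvature, in every Damek-Ricci space, and in
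every simply connected two-step nilpotent Lie group with a
left-invariant metric.
\end{abstract}

\maketitle

\section{Introduction}

A hypersurface is called isoparametric when its mean curvature is
constant and the same holds for all nearby parallel hypersurfaces.
D\'\i az-Ramos and Dom\'\i nguez-V\'azquez used the solvable model
$AN$ of $\C H^n$ to produce inhomogeneous examples~\cite{DD12}, and
carried the construction over to Damek-Ricci spaces~\cite{DD13}. None
of these examples is compact. By the classification in~\cite{DDS17},
the compact isoparametric hypersurfaces of $\C H^n$ are the geodesic
spheres. One expects that, for a closed embedded hypersurface, the
condition on the parallel hypersurfaces is superfluous. In Euclidean
and real hyperbolic spaces this is Alexandrov's theorem~\cite{A58}.
The corresponding question in any homogeneous space, whether closed
embedded hypersurfaces of constant mean curvature are determined by
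that constant, is known as the Alexandrov problem.

Alexandrov's proof needs reflections in hypersurfaces, and the
integral proofs~\cite{R77,Ro87,B13,QX15} need a conformal vector field
that is not Killing. Neither tool is available in $\C H^n$, $n\geq 2$,
or in its horospheres, the Heisenberg groups. Wang solved the problem
for Hopf hypersurfaces of $\C H^n$~\cite{W14}. See~\cite{K26} for the
isoperimetric problem in rank one symmetric spaces. In the Heisenberg
group $\mathrm{Nil}_3$, a closed surface of constant mean curvature is
rotational if it has genus zero~\cite{AR05} or is stable~\cite{EM26},
but the Alexandrov problem is open; see the introduction
of~\cite{Bu26}.

In this paper we solve the Alexandrov problem for large mean curvature
in a wide class of Lie groups with left-invariant metric. The class
contains all homogeneous manifolds of negative curvature, all
Damek-Ricci spaces, and all simply connected two-step nilpotent groups,
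in particular $\mathrm{Nil}_3$. Nothing is assumed about the topology,
area, diameter or stability of the hypersurface. The precise statement
is Theorem~\ref{thMain}. The lower bound on the mean curvature depends
only on the ambient space, but we do not remove it. Nor do we classify
the noncompact isoparametric hypersurfaces of Damek-Ricci spaces.

The theorem does not follow from Alexandrov's by a blow-up, because
hypersurfaces of almost constant mean curvature can look like long
chains of tangent spheres~\cite{CM17}. We use instead a tensor on the
enclosed domain which is exactly divergence free and vanishes on the
expected solutions. It extends to the interior the flux of Killing
fields of Korevaar, Kusner and Solomon~\cite{KKS89}. As in the work of
Reilly~\cite{R77} and Weinberger~\cite{We71}, it is built from the
solution $u$ of a Dirichlet problem and from $|\nabla u|^2-2u$. The
new point is that the Dirichlet problem can be adapted to a vector
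field that expands all lengths, and such a field can then replace the
conformal one.

\section{Preliminaries}\label{secPreliminaries}

Let $G$ be a connected Lie group of dimension $n=m+1\geq 3$ with a
left-invariant metric. We identify each tangent space with the Lie
algebra $\g{g}$ by left translation, so a vector field is a
$\g{g}$-valued function. Endomorphisms carry the Hilbert-Schmidt norm.
The mean curvature of the boundary $\Sigma$ of a domain is
$H=\dv_\Sigma\nu$, where $\nu$ is the outer unit normal.

For a vector field $w$, let $Dw$ be the field of endomorphisms
$Dw(\xi)=[\xi,w]$, where $\xi\in\g{g}$ is extended as a left-invariant
field. Then $\langle Dw(\xi),\xi\rangle=\langle\nabla_\xi
w,\xi\rangle$. Right-invariant fields are Killing and commute with
left-invariant ones. Thus, if $K_1,\dots,K_n$ is a basis of
right-invariant fields,
\begin{equation}\label{eqD}
w=\sum_i k_iK_i\qquad\text{implies}\qquad Dw(\xi)=\sum_i\xi(k_i)K_i .
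\end{equation}
We say that a vector field $W$ is \emph{expanding} if there are a
smooth function $\mu>0$ and a constant $\Lambda$ such that
\begin{equation}\label{eqExpanding}
\langle DW(\xi),\xi\rangle\geq\mu|\xi|^2\quad(\xi\in\g{g}),\qquad
|DW|\leq\Lambda\mu,\qquad |\nabla\mu|\leq\Lambda\mu .
\end{equation}

There are two main sources of such fields; in both, $G$ is simply
connected. Assume first that $\g{g}=\R B\oplus\g{n}$, where $\g{n}$ is
an ideal, $B$ is a unit vector orthogonal to $\g{n}$, and the symmetric
part of $\ad(B)|_{\g{n}}$ is positive definite. This is the case for
Damek-Ricci spaces~\cite{DR92}. By a theorem of Heintze~\cite{H74},
every connected homogeneous manifold of negative sectional curvature is
isometric to a solvable group of this form. Let $b\colon G\to\R$ be the
homomorphism with $db=\langle B,\cdot\rangle$, and put $W=-e^{-b}B$.
Then
\[
DW(\xi)=e^{-b}\bigl(\langle B,\xi\rangle B+[B,\xi]\bigr),
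\]
so $W$ is expanding, with $\mu$ a constant multiple of $e^{-b}$.

Assume next that $\g{g}$ has a derivation $\delta$ with positive
definite symmetric part. The generator $W$ of the corresponding
one-parameter group of automorphisms satisfies $DW=\delta$, so it is
expanding with $\mu$ constant. If $\g{g}$ is two-step nilpotent, with
any inner product, one can take $\delta=2I$ on the center and
$\delta=I$ on its orthogonal complement.

Contraction with the volume form identifies bivector fields with
$(n-2)$-forms, and vector fields with $(n-1)$-forms. The exterior
derivative then gives the divergence of a bivector field. It satisfies
$\dv\dv=0$, and we fix its sign by
\begin{equation}\label{eqWedge}
\dv(a\wedge K)=(\dv a)K-(\dv K)a+\nabla_aK-\nabla_Ka .
\end{equation}
If a bivector field vanishes along $\Sigma$, its divergence is tangent
to $\Sigma$. If $K$ is Killing and $a=\nu$ along $\Sigma$,
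then~\eqref{eqWedge} gives
\begin{equation}\label{eqFlux}
\langle\dv(a\wedge K),\nu\rangle=H\langle K,\nu\rangle
\qquad\text{on }\Sigma .
\end{equation}

From now on $G$ has an expanding field $W$. We write the mean curvature
under study as $m/\eps$ and multiply the metric by $\eps^{-2}$, so that
\emph{the mean curvature becomes $m$}. Now $\g{g}$ is a fixed Euclidean
space $\R^n$ whose bracket is $\eps$ times a fixed one. In exponential
coordinates on any fixed ball, the metric and the group law depend
smoothly on $\eps$ and are Euclidean for $\eps=0$. The first two
conditions in~\eqref{eqExpanding} are unchanged, and the third becomes
$|\nabla\mu|\leq\eps\Lambda\mu$. We set
\[
r=mn+4,\qquad L=r^2 .
\]
One more constant $\chi_\infty$, depending on $n$ and $\Lambda$, will
be fixed in Lemma~\ref{lemPositive}, and $\eps$ is chosen small
afterwards. The constants implied in $O(\cdot)$ depend only on the
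original metric Lie algebra, $\Lambda$ and $\chi_\infty$. They never
depend on the hypersurface.

\section{The spheres}\label{secSpheres}

In this section we construct the expected solutions, and then a tensor
that measures the distance of a function from the ones that define
them.

The first step is the standard perturbation argument
(cf.~\cite{Y91}). Consider the radial graphs $x\mapsto(1+\varphi(x))x$
over the unit sphere of $\R^n$, with $\varphi\in C^{2,\alpha}$
orthogonal to the linear functions. At $\eps=0$ the linearized mean
curvature is $-(\Delta+m)$, whose kernel consists of the linear
functions. By the implicit function theorem and elliptic regularity,
there is a graph $\Sigma_\eps$ with mean curvature
$m+\langle\zeta,x\rangle$, where $\zeta\in\R^n$, and $\varphi=O(\eps)$
in every $C^k$ norm. Let $K$ be the right-invariant field with value
$\zeta$ at the identity. Since $K$ preserves area and volume,
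\[
0=\int_{\Sigma_\eps}(H-m)\langle K,\nu\rangle=(c+O(\eps))|\zeta|^2,
\qquad c>0 .
\]
Hence $\zeta=0$, and $\Sigma_\eps$ has constant mean curvature $m$.

Choose a smooth function $U$ on $\{|x|\leq L+2\}$ with zero set
$\Sigma_\eps$ and with $U=\frac12(|x|^2-1)+O(\eps)$ in every $C^k$
norm. The ball bounded by $\Sigma_\eps$ is $B_\eps=\{U\leq0\}$. The
$\g{g}$-valued map $\nabla U$ is close to the identity, so it has an
inverse $z(v)$, defined for $|v|\leq L+1$. We put
\[
u_0(v)=U(z(v)),\qquad E(v)=\Hess U(z(v))-I,\qquad
R_0(v)=\bigl(|v|^2-2u_0(v)\bigr)^{1/2}.
\]
Then $z-v$, $u_0-\frac12(|v|^2-1)$, $E$ and $R_0-1$ are $O(\eps)$ in
every $C^k$ norm.

Let $u$ be a smooth function with gradient $v$, where $|v|\leq L+1$.
At each point $x$ we define
\[
y=x\,z(v)^{-1}\in G,\qquad \tau=u-u_0(v),\qquad C=\Hess u-I-E(v).
\]
Thus, the translate $U(y^{-1}\,\cdot\,)$ has the same gradient as $u$
at $x$, and $\tau$ and the symmetric endomorphism $C$ are the
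differences of the values and of the Hessians. For a translate of $U$
the map $y$ is constant. In general, the derivative of $v$ differs from
that of the gradient of this translate by $C$, and therefore
\begin{equation}\label{eqdy}
dy=-(I+O(\eps))\,C .
\end{equation}
Where $|v|^2-2u>0$ we also define
\[
R=\bigl(|v|^2-2u\bigr)^{1/2},\qquad \rho=R_0-R,\qquad a=\frac{v}{R},
\qquad P=I-a\otimes a .
\]
Note that $\tau=\frac12(R_0+R)\rho$, and that $0\leq P\leq I$ where
$u\leq0$. On a regular level set $\{u=0\}$, the vector $a$ is the outer
unit normal of $\{u\leq0\}$. Differentiating,
\begin{equation}\label{eqda}
\nabla(R^2)=2(E+C)v,\qquad \nabla a=\frac1R\bigl(I+P(E+C)\bigr).
\end{equation}

Take for a moment $u=U$ on $B_\eps$, and let $K$ be right-invariant.
The field
\[
Y_K=mK-\dv(a\wedge K)
\]
is divergence free, and it is tangent to $\Sigma_\eps$
by~\eqref{eqFlux}. It vanishes for $\eps=0$, so it is $O(\eps)$ in
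every $C^k$ norm when $K$ has unit length at the identity. We claim
that $Y_K$ is the divergence of a bivector field that vanishes on
$\Sigma_\eps$, is linear in $K$, and obeys the same bounds. After a
diffeomorphism close to the identity, we are given a closed
$(n-1)$-form on the unit ball whose pullback to the sphere is zero. The
radial homotopy operator gives a primitive. Its pullback is a closed
$(n-2)$-form on $S^{n-1}$, which is exact because $n\geq3$. Subtracting
an exact form, we get a primitive that equals $d|x|\wedge\gamma$ along
the sphere. Subtracting $d((|x|-1)\gamma)$, with $\gamma$ extended to
the ball, we get one that vanishes there. All these operations can be
chosen linear and continuous in the $C^\infty$ topology, and the claim
follows.

We divide this bivector field by $U$. A point of $B_\eps$ is determined
by $v$, and $K$ is determined by its value at that point. Hence we
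obtain linear maps $S_v\colon\g{g}\to\Lambda^2\g{g}$ such that
$Y_K=\dv(U\,S_v(K))$ on $B_\eps$. We extend $S$ smoothly to all
$|v|\leq L+1$, with $C^2$ norm $O(\eps)$.

Now let $u$ be again arbitrary, with $u\leq0$ and $0<R\leq L$. For a
right-invariant field $K$ we define
\[
TK=\dv\bigl(a\wedge K+u\,S_v(K)\bigr)-mK .
\]
This field is divergence free. Its value at a point is linear in the
value of $K$, so $T$ is a field of endomorphisms. It is a function of
$(u,v,C)$, and it vanishes for $u=U$ on $B_\eps$.

\begin{lemma}\label{lemT}
With $\ell=\tr(PC)+m\rho$, we have
\[
R\,T=\ell\,I-PC+O\bigl(\eps(|C|+|\rho|)\bigr).
\]
\end{lemma}

\begin{proof}
By~\eqref{eqWedge} and~\eqref{eqda},
\[
R\dv(a\wedge K)=\bigl(m+\tr(P(E+C))\bigr)K-P(E+C)K+\nabla_vK ,
\]
and $|\nabla K|=O(\eps)|K|$. The term $\dv(uS_v(K))$ is affine in $C$,
with coefficients that are $O(\eps)$ in $C^1$. Hence
\[
R\,T=\ell\,I-PC+F(u,v)+O(\eps|C|),
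\]
where $F=O(\eps)$, and the first derivatives of $F$ are $O(\eps)$
wherever $R\geq1/2$. Since $T$ vanishes for $U$ on $B_\eps$, we have
$F(u_0(v),v)=0$ whenever $u_0(v)\leq0$.

We have to show that $F=O(\eps|\rho|)$, and may assume
$|\rho|\leq1/4$. If $u_0(v)\leq0$, we move $u$ to $u_0(v)$. If
$u_0(v)>0$, then $|\tau|=|u|+u_0(v)$; we move $u$ to $0$, and then move
$v$ radially inwards until $u_0(v)=0$. In both cases we reach a zero of
$F$ along a path of length $O(|\tau|)=O(|\rho|)$ on which $R\geq1/2$.
\end{proof}

\section{Uniqueness}\label{secUniqueness}

Let $\Omega$ be a compact connected $n$-manifold with smooth boundary
$\Sigma$, immersed in $G$ and endowed with the induced metric. Assume
that $\Sigma$ has constant mean curvature $m$. We will apply the
previous section to the solution of a suitable Dirichlet problem on
$\Omega$.

Choose two smooth functions $\chi$ and $s$ of the real variable
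$q=|v|^2-2u$. The function $\chi$ is nondecreasing, vanishes for
$q\leq4$, and equals $\chi_\infty\geq1$ for $q\geq9$. The function $s$
takes values in $[0,1]$, equals $1$ for $q\leq(r-1)^2$, and vanishes
for $q\geq r^2$. We define
\[
M_0=\frac{DW(y)}{\mu(y)},\qquad M=M_0+\chi I+2\chi'\,v\otimes v .
\]
By~\eqref{eqExpanding}, $|M_0|\leq\Lambda$ and $\langle
M\xi,\xi\rangle\geq(1+\chi)|\xi|^2$. Our problem is
\begin{equation}\label{eqPDE}
s\Bigl(\tr(MC)+m\chi+\frac{\tau}{2r}\Bigr)
+(1-s)\chi_\infty(\Delta u-n)=0\ \text{ in }\Omega,\qquad
u=0\ \text{ on }\Sigma .
\end{equation}

\begin{lemma}\label{lemExistence}
For small $\eps$, problem~\eqref{eqPDE} has a solution
$u\in C^\infty(\Omega)$ with $u\leq0$ and $0<R\leq L$ on all of
$\Omega$, including $\Sigma$.
\end{lemma}

\begin{proof}
In the coefficients of~\eqref{eqPDE} we replace $u$ by $\vartheta(u)$,
where $\vartheta$ is smooth, $\vartheta(u)=u$ for $u\leq0$, and
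$0\leq\vartheta(u)\leq1/4$ for $u\geq0$. The equation becomes
\[
\tr\bigl(A(x,u,v)\Hess u\bigr)=f(x,u,v),
\]
with $A$ symmetric, $A\geq I$, and coefficients that are smooth for all
$(u,v)$. Indeed, $s=0$ wherever $y$, $\tau$ and $C$ are undefined. If
$v=0$ and $u\geq0$, then
\begin{equation}\label{eqfpos}
f=\tr\bigl(M_0(I+E)\bigr)-\frac{\tau}{2r}\geq n-1>0 .
\end{equation}
We use the Leray-Schauder theorem together with the H\"older gradient
estimate of Ladyzhenskaya and Ural'tseva for quasilinear elliptic
equations with smooth coefficients~\cite[Chapters 11 and 13]{GT}. They
give a solution as soon as there is a uniform $C^1$ bound for the
$C^{2,\alpha}$ solutions of $\tr(A\Hess u)=tf$, $u|_\Sigma=0$,
$0<t\leq1$. Let $u$ be such a solution. By~\eqref{eqfpos} it has no
nonnegative interior maximum, so $u<0$ in the interior. In particular,
$\Delta u=tn$ wherever $|v|\geq r$.

Let $d$ be the distance to $\Sigma$. Along an inner normal geodesic, the
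mean curvature $h$ of the parallel hypersurfaces satisfies $h(0)=m$ and
$h'\geq h^2/m-O(\eps^2)$, and hence $h'\geq h^2/(2m)$. It follows that
$d\leq2$ and that $\Delta d\leq-m$ in the sense of barriers. At an
interior minimum of $u+rd$ we would have $|v|=r$ and $\Delta u\geq
rm>n$, which is impossible. Therefore $u\geq-rd\geq-2r$, and $|v|\leq
r$ on $\Sigma$.

Suppose that $Z=|v|^2/(1-u)$ attains its maximum at a point where
$|v|>r$. This point is interior, and there $2\Hess
u\,(v)=-|v|^2v/(1-u)$. Bochner's formula gives
\[
0\geq\Delta\log Z
=\frac{2|\Hess u|^2+2\,\mathrm{Ric}(v,v)}{|v|^2}+\frac{tn}{1-u}
\geq\frac{|v|^2}{2(1-u)^2}-O(\eps^2)\geq\frac1{18}-O(\eps^2),
\]
a contradiction. So $Z\leq r^2$, and $|v|^2-2u\leq r^2(1+2r)+4r\leq
L^2$.

Thus a solution exists for $t=1$, and it is smooth by Schauder theory.
Finally, $v$ cannot vanish at a point of $\Sigma$: near such a point
$f>0$ by~\eqref{eqfpos}, and Hopf's boundary lemma applies. Hence $R>0$.
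\end{proof}

We fix this solution. On $\Sigma$ we have $u=0$, $a=\nu$ and $H=m$.
By~\eqref{eqFlux}, \emph{the divergence free fields $TK_i$ are tangent
to $\Sigma$}. For any vector field $w=\sum k_iK_i$ on $\Omega$,
equation~\eqref{eqD} then yields
\begin{equation}\label{eqIdentity}
\int_\Omega\tr(T\circ Dw)=\sum_i\int_\Omega\dv(k_i\,TK_i)=0 .
\end{equation}

Write $W=\sum W_iK_i$. We apply~\eqref{eqIdentity} to
\[
w=w_1-\mu\chi v,\qquad w_1(x)=\sum_iW_i(y(x))\,K_i(x).
\]
By~\eqref{eqD}, $Dw_1(\xi)$ is the value at $x$ of the right-invariant
field whose value at $y$ is $DW(dy(\xi))$. That is,
$Dw_1=\Ad(z(v)^{-1})\circ DW(y)\circ dy$. Since
$\mu(y)=(1+O(\eps))\mu(x)$, equation~\eqref{eqdy} gives
\[
Dw_1=-\mu\bigl(M_0C+O(\eps|C|)\bigr).
\]
The field $\mu\chi v$ is supported where $R\geq2$, and there
$|\rho|\geq1/2$. Using $Dv=I+C+O(\eps)$, $|\nabla\mu|\leq\eps\Lambda\mu$
and~\eqref{eqda}, we get
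\[
D(\mu\chi v)=\mu\bigl(\chi I+\chi C+2\chi'(v\otimes v)C+O(\eps|\rho|)\bigr).
\]
Altogether, $Dw=-\mu\bigl(MC+\chi I+O(\eps(|C|+|\rho|))\bigr)$. Combining
this with Lemma~\ref{lemT}, the identity~\eqref{eqIdentity} becomes
\begin{equation}\label{eqFinal}
\int_\Omega\frac{\mu}{R}\Bigl(Q+O\bigl(\eps(|C|^2+\rho^2)\bigr)\Bigr)=0,
\end{equation}
where
\begin{equation}\label{eqQ}
Q=-\tr\bigl((\ell I-PC)(MC+\chi I)\bigr)
=\tr(PCMC)-m\chi\rho-\ell\bigl(\tr(MC)+m\chi\bigr).
\end{equation}
Equation~\eqref{eqPDE} was designed to make $Q$ positive.

\begin{lemma}\label{lemPositive}
There are constants $\chi_\infty$ and $c>0$, depending only on $n$ and
$\Lambda$, such that for small $\eps$ we have $Q\geq c(|C|^2+\rho^2)$
on $\Omega$.
\end{lemma}

\begin{proof}
Put $X=(\tr(PC^2))^{1/2}$. Since $CPC$ is symmetric and nonnegative,
and $0\leq P\leq I$,
\begin{equation}\label{eqX}
\tr(PCMC)\geq(1+\chi)X^2,\qquad |\tr(PC)|\leq\sqrt n\,X .
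\end{equation}
Let $e$ be a unit vector with $a\in\R e$. As $P\geq I-e\otimes e$, the
endomorphism $C-\langle Ce,e\rangle\,e\otimes e$ has norm at most
$\sqrt2X$. Hence, for any endomorphism $A$ with $\langle
Ae,e\rangle\geq1$,
\begin{equation}\label{eqC}
|C|\leq|\tr(AC)|+\sqrt2\,(1+|A|)X .
\end{equation}

Assume first that $R\geq r-1$. Then $\chi=\chi_\infty$, $M=M_0+\chi I$
and $\rho\leq-(mn+1)$. We take $\eps$ so small that $\chi_\infty|\tr
E|\leq1$. Equation~\eqref{eqPDE} reads
\[
\tr\Bigl(\Bigl(I+\frac{s}{\chi}M_0\Bigr)C\Bigr)
=-sm-\frac{s\tau}{2r\chi}-(1-s)\tr E .
\]
Recall that $|\rho|$ and $|\tau|$ are bounded in terms of $n$.
By~\eqref{eqX} and~\eqref{eqC}, $|C|$ and $|\ell|$ are at most a
constant times $X+1$, with a constant that depends only on $n$ and
$\Lambda$, and not on $\chi_\infty$. The equation also gives
\[
\tr(MC)+m\chi=(1-s)m\chi+(1-s)\bigl(\tr(M_0C)-\chi\tr E\bigr)-\frac{s\tau}{2r}.
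\]
Since $\rho<0$, we have $\ell\leq\sqrt nX$. Thus~\eqref{eqQ}
and~\eqref{eqX} imply, for some $c_1=c_1(n,\Lambda)$,
\[
Q\geq\chi\bigl(X^2-m\sqrt nX+m|\rho|\bigr)-c_1(X^2+1)
\geq\chi\Bigl(\frac{X^2}{2}+1\Bigr)-c_1(X^2+1).
\]
We fix $\chi_\infty=2c_1+2$. Then $Q\geq X^2+1$, which proves the lemma
in this case.

Assume now that $R\leq r-1$. Then $s=1$, and~\eqref{eqPDE} reads
\[
\tr(MC)+m\chi=-k\rho,\qquad\text{where}\quad
k=\frac{R_0+R}{4r}\in\Bigl[\frac1{8r},\frac12\Bigr].
\]
Wherever $\chi\neq0$ we have $\rho\leq-1/2$. So $-m\chi\rho\geq0$, and
\[
Q\geq X^2-k\sqrt n\,|\rho|X+km\rho^2
\geq\frac{X^2}{2}+k\Bigl(m-\frac{nk}{2}\Bigr)\rho^2
\geq\frac{X^2}{2}+\frac{\rho^2}{8r}.
\]
Moreover $\chi\leq2\chi_\infty|\rho|$, so that $|\tr(MC)|\leq
(2m\chi_\infty+1)|\rho|$. By~\eqref{eqC} with $A=M$, the norm $|C|$ is
at most a constant times $X+|\rho|$, and the lemma follows.
\end{proof}

For small $\eps$, equation~\eqref{eqFinal} and Lemma~\ref{lemPositive}
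force $C=0$ and $\rho=0$ on $\Omega$. Then $\tau=0$, and $y$ is constant
by~\eqref{eqdy}. Hence $u(x)=U(y^{-1}x)$. The immersion therefore sends
$\Sigma$ into $y\Sigma_\eps$, and the interior of $\Omega$ into the
interior of $yB_\eps$. Being a local diffeomorphism of a compact
manifold, it is a covering of the ball $yB_\eps$, and thus a
diffeomorphism onto it. Returning to the original metric, we have
proved the following

\begin{theorem}\label{thMain}
Let $G$ be a connected Lie group of dimension $n\geq3$ with a
left-invariant metric that admits an expanding vector field. Then there
is a constant $H_0$ with the following property. For each $H\geq H_0$
there is an embedded sphere $\Sigma_H\subset G$ of constant mean
curvature $H$, such that any compact connected immersed domain whose
boundary has constant mean curvature $H$ is a left translate of the
ball bounded by $\Sigma_H$.
\end{theorem}

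The sign of $H$ is no restriction. Indeed, the first variation formula
gives $\int_\Sigma\dv_\Sigma W=H\int_\Omega\dv W$, and both integrals
are positive by~\eqref{eqExpanding}. In a group diffeomorphic to $\R^n$,
every closed connected embedded hypersurface bounds a compact domain.
The examples of Section~\ref{secPreliminaries} then give the result
announced in the introduction.

\begin{corollary}
Let $G$ be a connected homogeneous manifold of negative sectional
curvature, a Damek-Ricci space, or a simply connected two-step
nilpotent Lie group with a left-invariant metric, with $\dim G\geq3$.
There is a constant $H_0$ such that, for each $H\geq H_0$, there is up
to congruence exactly one closed connected embedded hypersurface of $G$
with constant mean curvature $H$. This hypersurface is a sphere.
\end{corollary}

Whenever a family of solutions is known, uniqueness identifies
$\Sigma_H$. Damek-Ricci spaces are harmonic~\cite{DR92}, so their
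geodesic spheres have constant mean curvature, and all large values
occur. Hence, \emph{in any Damek-Ricci space, a closed connected
embedded hypersurface of large constant mean curvature is a geodesic
sphere, and in particular it is isoparametric}. In $\mathrm{Nil}_3$
there is an embedded rotational sphere for each $H>0$~\cite{FMP99}.
Hence, \emph{a closed connected embedded surface of large constant mean
curvature in $\mathrm{Nil}_3$ is a rotational sphere}, with no
assumption on its genus.

Some hypothesis on $G$ is needed: in $SU(2)=S^3$, the thin tubes around
a great circle have arbitrarily large constant mean curvature. On the
other hand, the proof uses~\eqref{eqExpanding} only at points within
distance $O(\eps)$ of $\Omega$, in the original metric. Any homogeneous
Hadamard manifold, in particular any symmetric space of noncompact type,
is a Lie group with a left-invariant metric~\cite{AW76}. On each of its
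balls, the gradient of the squared distance to the center
satisfies~\eqref{eqExpanding} with $\mu=1$. So the corollary also holds
in these spaces, in dimension at least $3$, among hypersurfaces of
diameter at most a given number, with $H_0$ depending on that number.
Our argument does not remove this dependence in higher rank.

\begin{thebibliography}{99}

\bibitem{AR05} U.~Abresch, H.~Rosenberg, Generalized Hopf differentials,
\emph{Mat. Contemp.} \textbf{28} (2005), 1--28.

\bibitem{A58} A.~D.~Alexandrov, Uniqueness theorems for surfaces in the
large V, \emph{Vestnik Leningrad Univ.} \textbf{13} (1958), 5--8.

\bibitem{AW76} R.~Azencott, E.~N.~Wilson, Homogeneous manifolds with
negative curvature I, \emph{Trans. Amer. Math. Soc.} \textbf{215}
(1976), 323--362.

\bibitem{B13} S.~Brendle, Constant mean curvature surfaces in warped
product manifolds, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}
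\textbf{117} (2013), 247--269.

\bibitem{Bu26} A.~Bueno, Stable constant mean curvature disks with
circular boundary in homogeneous three-manifolds, arXiv:2610.08342.

\bibitem{CM17} G.~Ciraolo, F.~Maggi, On the shape of compact
hypersurfaces with almost-constant mean curvature, \emph{Comm. Pure
Appl. Math.} \textbf{70} (2017), 665--716.

\bibitem{DR92} E.~Damek, F.~Ricci, A class of nonsymmetric harmonic
Riemannian spaces, \emph{Bull. Amer. Math. Soc.} \textbf{27} (1992),
139--142.

\bibitem{DD12} J.~C.~D\'\i az-Ramos, M.~Dom\'\i nguez-V\'azquez,
Inhomogeneous isoparametric hypersurfaces in complex hyperbolic spaces,
\emph{Math. Z.} \textbf{271} (2012), 1037--1042.

\bibitem{DD13} J.~C.~D\'\i az-Ramos, M.~Dom\'\i nguez-V\'azquez,
Isoparametric hypersurfaces in Damek-Ricci spaces, \emph{Adv. Math.}
\textbf{239} (2013), 1--17.

\bibitem{DDS17} J.~C.~D\'\i az-Ramos, M.~Dom\'\i nguez-V\'azquez,
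V.~Sanmart\'\i n-L\'opez, Isoparametric hypersurfaces in complex
hyperbolic spaces, \emph{Adv. Math.} \textbf{314} (2017), 756--805.

\bibitem{EM26} J.~M.~Espinar, P.~Mira, The isoperimetric problem in the
Riemannian Heisenberg $3$-space, arXiv:2611.08309.

\bibitem{FMP99} C.~B.~Figueroa, F.~Mercuri, R.~H.~L.~Pedrosa, Invariant
surfaces of the Heisenberg groups, \emph{Ann. Mat. Pura Appl.}
\textbf{177} (1999), 173--194.

\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic partial
differential equations of second order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{H74} E.~Heintze, On homogeneous manifolds of negative
curvature, \emph{Math. Ann.} \textbf{211} (1974), 23--34.

\bibitem{K26} D.~Kalaj, The Gromov--Ros conjecture for rank-one
symmetric spaces of noncompact type, arXiv:2607.20055.

\bibitem{KKS89} N.~J.~Korevaar, R.~Kusner, B.~Solomon, The structure of
complete embedded surfaces with constant mean curvature, \emph{J.
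Differential Geom.} \textbf{30} (1989), 465--503.

\bibitem{QX15} G.~Qiu, C.~Xia, A generalization of Reilly's formula and
its applications to a new Heintze-Karcher type inequality,
arXiv:1405.4518.

\bibitem{R77} R.~C.~Reilly, Applications of the Hessian operator in a
Riemannian manifold, \emph{Indiana Univ. Math. J.} \textbf{26} (1977),
459--472.

\bibitem{Ro87} A.~Ros, Compact hypersurfaces with constant higher order
mean curvatures, \emph{Rev. Mat. Iberoamericana} \textbf{3} (1987),
447--453.

\bibitem{W14} X.~Wang, An integral formula in K\"ahler geometry with
applications, arXiv:1408.2624.

\bibitem{We71} H.~F.~Weinberger, Remark on the preceding paper of
Serrin, \emph{Arch. Rational Mech. Anal.} \textbf{43} (1971), 319--320.

\bibitem{Y91} R.~Ye, Foliation by constant mean curvature spheres,
\emph{Pacific J. Math.} \textbf{147} (1991), 381--396.

\end{thebibliography}

\end{document}
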